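\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\fpl}{(-\Delta)^s_p}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\PV}{\mathrm{P.V.}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Boundary expansions for the fractional $p$-Laplacian]{Smoothness of the fractional normal derivative and complete boundary expansions for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

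\begin{abstract}
Let $u$ be a positive solution of the Dirichlet problem for $\fpl u=f(x,u)$ with smooth data, and let $d$ be the distance to the boundary. Hopf's lemma says that $u/d^s$ has positive boundary values. For all $0<s<1$ and $1<p<\infty$ we prove that these boundary values form a $C^\infty$ function, and that $u/d^s$ has a complete asymptotic expansion in powers of $d$ and $\log d$ with smooth coefficients. In contrast with the linear case, the expansion is in general not a Taylor series, even for the torsion function of a ball.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}
For $0<s<1$ and $1<p<\infty$ the fractional $p$-Laplacian is, up to a constant,
\[
\fpl u(x)=\PV\int_{\R^n}G\big(u(x)-u(y)\big)K(x-y)\,dy,\qquad G(t)=|t|^{p-2}t,\quad K(z)=|z|^{-n-sp}.
\]
Let $n\ge2$, let $\Omega\subset\R^n$ be a bounded domain with $C^\infty$ boundary, and put $d=\operatorname{dist}(\cdot,\R^n\setminus\Omega)$. We study bounded weak solutions $u\in W^{s,p}(\R^n)$ of
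\begin{equation}\label{DP}
\fpl u=f(x,u)\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^n\setminus\Omega,\qquad \inf_\Omega u/d^s>0,
\end{equation}
where
\begin{equation}\label{f}
f(x,u)=\sum_{i=1}^L f_i(x,u)\,u^{q_i},\qquad f_i\in C^\infty(\R^n\times\R),\quad q_i\ge0.
\end{equation}
The last condition in \eqref{DP} is the conclusion of Hopf's lemma. It holds for every nontrivial nonnegative solution when $f\ge0$ \cite{DQ}. So \eqref{DP} covers the torsion function, the first eigenfunction and the bounded positive solutions of Lane--Emden equations.

For $p=2$ the boundary behavior is well understood. Ros-Oton and Serra \cite{RS} showed that $u/d^s$ is H\"older continuous up to the boundary. Grubb \cite{Gr} showed that $u/d^s\in C^\infty(\overline\Omega)$ when the right-hand side is a smooth function of $x$, and Abatangelo and Ros-Oton \cite{AR} developed the corresponding Schauder theory. These proofs use the linearity of the operator.

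For $p\ne2$ the theory has concerned the first term only. Iannizzotto, Mosconi and Squassina \cite{IMS1} proved that $|u|\le Cd^s$. Li and Zhang \cite{LZ} showed for $p>2$ that $\fpl(1-|x|^2)_+^s$ is bounded in the ball, and used this barrier to prove a pointwise Hopf lemma. H\"older continuity of $u/d^s$ in $\overline\Omega$, with an unspecified exponent, was proved in \cite{IMS2} for $p\ge2$ and in \cite{IM1} for $p<2$. It was recently extended to unbounded right-hand sides \cite{IM2} and to quotients of solutions in Reifenberg flat domains \cite{Ny}; see also the survey \cite{Ia}. In particular the fractional normal derivative
\[
a=(u/d^s)|_{\partial\Omega}
\]
exists, and it is positive and H\"older continuous. To our knowledge, the literature does not give even one derivative of $a$ for $p\neq2$. Our first result gives all of them. Near the boundary we use the coordinates $x=\theta+d\,\nu(\theta)$, where $\theta\in\partial\Omega$ and $\nu$ is the inner unit normal.

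\begin{Theorem}[Smoothness]\label{T1}
Let $0<s<1$, $1<p<\infty$, and let $u$ solve \eqref{DP}. Then $a\in C^\infty(\partial\Omega)$. Moreover, there are $\alpha,d_0>0$ such that in $\{0<d<d_0\}$ the function $u$ is smooth, has no critical point, and satisfies
\[
\big|\nabla_\theta^k(d\,\partial_d)^j\big(u/d^s-a(\theta)\big)\big|\le C_{jk}\,d^\alpha\qquad\text{for all }j,k\ge0.
\]
\end{Theorem}

Our second result describes $u$ to all orders in the normal direction. Define
\begin{equation}\label{Lambda}
\Lambda(\zeta)=\int_0^1\frac{(1-\lambda^s)^{p-2}\lambda^{s-1}}{(1-\lambda)^{1+sp}}\,(\lambda^{-\zeta}-1)(1-\lambda^{1+\zeta})\,d\lambda,\qquad -1-s<\re\zeta<s.
\end{equation}
This function continues meromorphically to the right. Let $\mathcal I$ be the set of nonempty finite sums of the following numbers: $1$, $s$, $sp$, the positive $sq_i$, and the zeros of $\Lambda$ with positive real part. By Lemma \ref{Lzero}, $\mathcal I$ has finitely many elements in each half-plane $\{\re\zeta<N\}$.

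\begin{Theorem}[Complete expansion]\label{T2}
Under the assumptions of Theorem \ref{T1} there are functions $a_{\zeta,j}\in C^\infty(\partial\Omega)$, finitely many for each $\zeta\in\mathcal I$, such that for every $N>0$
\[
\frac{u}{d^s}=a(\theta)+\sum_{\zeta\in\mathcal I,\ \re\zeta\le N}\ \sum_j a_{\zeta,j}(\theta)\,d^{\zeta}(\log d)^j+O(d^N).
\]
The remainder is still $O(d^N)$ after any number of derivatives $\nabla_\theta$ and $d\,\partial_d$.
\end{Theorem}

Our third result shows that Theorem \ref{T2} cannot be replaced by Grubb's conclusion $u/d^s\in C^\infty(\overline\Omega)$.

\begin{Theorem}[Failure of the Taylor expansion]\label{T3}
Suppose that $sp\notin\N_0+s\N_0$, and let $u$ solve \eqref{DP} with $f=1$. If $\Omega$ is a ball, or if $\Omega$ is arbitrary and $sp<1$, then $u/d^s$ is not $C^\infty$ up to $\partial\Omega$.
\end{Theorem}

For each $s$ the hypothesis excludes only a discrete set of values of $p$, which contains $p=2$. We make no claim about $u$ away from the boundary, or about boundary points where $a$ vanishes.

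There are two obstacles to differentiating the equation. First, $G$ is not smooth at $0$, and $u(x)-u(y)$ vanishes on a whole hypersurface. Second, the linearized operator has order $2-p(1-s)$, so it gains no derivatives when $p\ge2/(1-s)$. We remove the first obstacle by taking the level sets of $u$ as the unknown, as in the hodograph transform of Kinderlehrer and Nirenberg \cite{KN}. Then $G$ turns into a fixed weight, and the equation resembles that of nonlocal minimal graphs \cite{BFV,FV}. We avoid the second by reading derivatives as derivatives in a parameter, as in Angenent's work \cite{An}. An implicit function theorem is not available here. Lemma \ref{Lpar} replaces it, and needs only an $L^2$ coercivity estimate and a small Lipschitz bound. The expansion then follows by the Mellin transform method; compare \cite{Ma}.

Section \ref{S2} collects preliminary facts. Section \ref{S3} shows that the level sets near the boundary are Lipschitz graphs. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}. The letters $c,C$ denote positive constants that may depend on $u$ and may change between occurrences.

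\section{Preliminaries}\label{S2}
Put $M=\partial\Omega$ and $P(\theta,r)=\theta+r\nu(\theta)$. Fix $r_0$ such that $P$ is a diffeomorphism on $M\times(-2r_0,2r_0)$, and let $J$ be its Jacobian. Weak solutions are the critical points of $\mathcal E(v)-\int Fv$, where $F$ is the right-hand side and
\[
\mathcal E(v)=\frac1{2p}\iint|v(x)-v(y)|^pK(x-y)\,dx\,dy.
\]
We write $\varpi=\min\{1,p-1\}$ and often use that
\begin{equation}\label{G}
|G(t+t')-G(t)|\asymp|t'|\,(|t|+|t'|)^{p-2}.
\end{equation}
We need three known results.
\begin{enumerate}
\item[(F1)] If $\fpl u\in L^\infty(\Omega)$ and $u\in W^{s,p}(\R^n)$ vanishes outside $\Omega$, then $u\in C^s(\R^n)$ and $u/d^s\in C^{\alpha_0}(\overline\Omega)$ for some $\alpha_0>0$ \cite[Theorem 1.1]{IMS2}, \cite[Theorems 1.1 and 2.7]{IM1}.
\item[(F2)] $\fpl(x_n)_+^s=0$ in $\{x_n>0\}$ \cite{IMS1}.
\item[(F3)] Let $v_1,v_2$ be of class $W^{s,p}$ near a closed ball $\overline B$, with $\int|v_i|^{p-1}(1+|x|)^{-n-sp}<\infty$. If $\fpl v_1\le\fpl v_2$ weakly in $B$ and $v_1\le v_2$ outside $B$, then $v_1\le v_2$ in $B$ \cite[Proposition 2.10]{IMS1}.
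\end{enumerate}

The next lemma is standard; compare \cite{KKL}.

\begin{Lemma}\label{Ltouch}
Let $v$ be a continuous weak solution of $\fpl v=F$ near $x$, with $F$ continuous. Let $\phi\in C^2(\overline{B_\rho(x)})$ touch $v$ from above at $x$, and suppose that $q=\nabla\phi(x)\ne0$ if $p<2$. Put $T_\rho\phi=\PV\int_{|z|<\rho}G(\phi(x)-\phi(x+z))K(z)\,dz$. Then
\[
T_\rho\phi+\int_{|z|>\rho}G\big(v(x)-v(x+z)\big)K(z)\,dz\le F(x).
\]
The opposite inequality holds if $\phi$ touches from below. Moreover $T_\rho\phi\to0$ as $\rho\to0$, and $|T_\rho\phi|\le CL|q|^{p-2}\rho^{p-sp}$ whenever $|D^2\phi|\le L\le|q|/\rho$.
\end{Lemma}
\begin{proof}
The claims on $T_\rho\phi$ follow by subtracting the odd function $G(-q\cdot z)$ and using \eqref{G}, since $|q\cdot z|^{p-2}$ is integrable on spheres. The same estimate shows that the principal value converges uniformly under small changes of $x$ and $\phi$. Suppose that the inequality fails. Let $\tilde\phi=\phi+\eta(|\cdot-x|^2-r^2)$ in $B_\rho(x)$ and $\tilde\phi=v$ elsewhere. For small $\eta,r>0$ we have $\fpl\tilde\phi>F$ in $B_r(x)$ and $\tilde\phi\ge v$ outside this ball. Since $\tilde\phi(x)<v(x)$, this contradicts (F3).
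\end{proof}

Let $E$ be a Fr\'echet space, by default $C^\infty(M)$. We denote by $\cS^m$ the class of smooth $E$-valued functions $\psi$ of small $t>0$ such that
\[
(t\partial_t)^j\psi=O(t^{m'})\qquad\text{for all }j\ge0\text{ and all }m'<m.
\]
The class $\cQ^m$ consists of the sums of an element of $\cS^m$ and finitely many terms $c\,t^\zeta(\log t)^j$ with $c\in E$ and $\re\zeta<m$. We call these $\zeta$ the \emph{exponents} of the function.

Put $\widehat\psi(\zeta)=\int_0^\infty\psi(t)t^{-\zeta}\,dt/t$. We recall a consequence of Mellin inversion. A smooth function with bounded support belongs to $\cQ^m$ if and only if $\widehat\psi$ continues meromorphically from $\re\zeta\ll0$ to $\re\zeta<m$, with finitely many poles and with rapid decay as $|\im\zeta|\to\infty$ in closed strips. The poles are the exponents, and multiple poles correspond to logarithms. The following lemma is a form of the singular asymptotics lemma of \cite{BrS}.

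\begin{Lemma}\label{Lmellin}
Let $\Xi(\tau;y_1,y_2)$ vanish for large $\tau$ and for large $y_2$. Suppose that it belongs to $\cQ^m$ as a function of $\tau$ with values in $C^\infty([0,\infty)^2)$. Then
\[
I(t)=\int_0^\infty\Xi\big(\tau;(t/\tau)^s,t/\tau\big)\frac{d\tau}\tau
\]
belongs to $\cQ^m$. Each exponent of $I$ is an exponent of $\Xi$, or a number $is+j$ such that $y_1^iy_2^j$ occurs in the Taylor series of $\Xi$ at $y=0$. The order of a pole increases only where the two kinds coincide.
\end{Lemma}
\begin{proof}
We have $\widehat I(\zeta)=\int_0^\infty\widehat\Xi(\zeta;\xi^s,\xi)\,\xi^{-\zeta}\,d\xi/\xi$. Taylor's formula in $(y_1,y_2)$ continues this integral meromorphically, with an additional simple pole at each such $is+j$. Rapid decay is inherited from $\widehat\Xi$.
\end{proof}
The construction is linear and continuous in $\Xi$, so further parameters can be carried along.

\begin{Lemma}\label{Lzero}
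The function $\Lambda$ is meromorphic in $\re\zeta>-1-s$. In each strip $-1\le\re\zeta\le N$ it satisfies $\re\Lambda\le-c<0$ for large $|\im\zeta|$. In particular it has finitely many zeros in the strip.
\end{Lemma}
\begin{proof}
The integrand in \eqref{Lambda} is $g(\lambda)(\lambda^{-\zeta}+\lambda^{1+\zeta}-1-\lambda)$ with $g>0$. The integral over $(1-\delta,1)$ is entire. Its real part is at most its value at $\re\zeta$, which is $O(\delta^{p-sp})$ in the strip. On $(0,1-\delta)$ the function $g$ is an absolutely convergent series in the powers $\lambda^{s-1+is+j}$. Integrating term by term gives the continuation. It also shows that the contributions of $\lambda^{-\zeta}$ and $\lambda^{1+\zeta}$ tend to $0$ as $|\im\zeta|\to\infty$. What remains is $-\int_0^{1-\delta}g(\lambda)(1+\lambda)\,d\lambda$. Now take $\delta$ small.
\end{proof}

\section{A Hopf lemma for the gradient}\label{S3}
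\begin{Proposition}\label{Pgrad}
The solution $u$ is locally Lipschitz in $\{0<d<d_0\}$ for some $d_0>0$. At almost every point of this set,
\[
\nabla u\big(P(\theta,r)\big)=s\,a(\theta)\,r^{s-1}\big(\nu(\theta)+o(1)\big)\qquad\text{as }r\to0,\text{ uniformly in }\theta.
\]
\end{Proposition}
For $f=0$ and $2\le p<2/(1-s)$, estimates of this kind are proved in \cite{GJS,Ny}. We use the doubling of variables that was brought to this operator in \cite{BT,BS}. The pairing of $z$ with $z+h$ in Step 2 is related to the coupling in \cite{LW}.

\begin{proof}
Step 1. \emph{Rescaling.} Take $\theta_k\in M$, $R_k\to0$ and rotations $O_k$ with $O_ke_n=\nu(\theta_k)$. Set
\[
v_k(x)=\frac{u\big(P(\theta_k,4R_k)+R_kO_kx\big)}{a(\theta_k)R_k^s},\qquad U(x)=(x_n+4)_+^s,\qquad e=\nabla U(0).
\]
By (F1), the $v_k$ have bounded $C^s(\R^n)$ seminorms and converge to $U$ locally uniformly. By \eqref{f}, $\fpl v_k=F_k$ in $B_3$, where
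\begin{equation}\label{Fk}
|F_k(y)-F_k(x)|\le o(1)\big(|y-x|+|v_k(y)-v_k(x)|\big).
\end{equation}
Consider the following statement.
\begin{enumerate}
\item[$(H_\gamma)$] For each $\eps\in(0,|e|/4)$ there is $\rho_0>0$ such that, for every sequence as above and all large $k$, we have $|v_k(y)-v_k(0)-e\cdot y|\le\eps|y|^\gamma$ for $|y|\le\rho_0$.
\end{enumerate}
The proposition follows from $(H_1)$. Every point of $B_2$ is the center of another rescaling of comparable size. Hence $(H_\gamma)$ implies that the $v_k$ are bounded in $C^\gamma(B_2)$ for large $k$. We prove only upper bounds in $(H_\gamma)$, since the same arguments apply to $-v_k$. We write $v=v_k$.

For $0<r<1$ put $K_r=\min\{K,r^{-n-sp}\}$ and
\[
\Psi_r(x,\lambda)=\int G(\lambda-v(\xi))K_r(x-\xi)\,d\xi.
\]
Suppose that $\phi^+$ touches $v$ from above at $y$ and that $\phi^-$ touches $v$ from below at $x$. Put
\[
h=y-x,\qquad \ell=|h|,\qquad b(z)=v(x)-v(x+z),\qquad E(z)=v(y)-v(y+z)-b(z).
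\]
For $\rho<r$, Lemma \ref{Ltouch} gives
\begin{multline}\label{two}
\int_{\rho<|z|<r}\big[G(b+E)-G(b)\big](K-K_r)\,dz+\Psi_r(y,v(y))-\Psi_r(x,v(x))\\
\le F_k(y)-F_k(x)+|T_\rho\phi^+|+|T_\rho\phi^-|+C\rho^nr^{-n-sp}.
\end{multline}

Step 2. Let $\bar\gamma=1$ if $sp>p-2$, and $\bar\gamma=sp/(p-1)$ otherwise. We prove $(H_{\bar\gamma})$. It is enough to find $\delta'=\delta'(s,p)>0$ with the following property: if $s\le\gamma<\bar\gamma$ and the $v_k$ are bounded in $C^\gamma(B_2)$, then $(H_{\gamma'})$ holds for $\gamma'=\min\{\gamma+\delta',\bar\gamma\}$.

Let $\omega(t)=t^{\gamma'}-t^{\gamma'+\delta'}$ and let $N$ be a large even integer. Choose $\rho_0<1/4$ such that $(2\rho_0)^{\delta'}\le1/2$ and $|\nabla U-e|\le\eps/4$ in $B_{2\rho_0}$. If the upper bound in $(H_{\gamma'})$ fails, then along a subsequence
\[
v(y)-v(x)-e\cdot(y-x)-\eps\,\omega(|y-x|)-|x|^N
\]
has a positive maximum on $\overline{B}_{\rho_0}\times\overline{B}_{\rho_0}$. Since $v\to U$, the maximum points $(x,y)$ tend to $(0,0)$. They satisfy $\ell>0$ and $|x|^N\le C\ell^\gamma$. We use \eqref{two} with $r=\rho_0/2$ and $\rho=\ell^{1+\delta}$, and we put $g=\gamma(p-1)-sp$.

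The test functions given by the maximum have gradients of size $\asymp\ell^{\gamma'-1}$ and Hessians $O(\ell^{\gamma'-2})$. Hence $|T_\rho\phi^\pm|\le C\ell^{g+\delta(p-sp)}$. The other terms on the right of \eqref{two}, and the difference of the $\Psi_r$, are $O(\ell^{\varpi\gamma})$.

Maximality gives $E(z)\ge|x|^N-|x+z|^N$, and we also have $|E|\le C\ell^\gamma$. Together these yield $E\ge-C\ell^{\gamma(1-1/N)}|z|$. Since $|b|+|b+E|\le C|z|^\gamma$, by \eqref{G} the negative part of the integrand in \eqref{two} contributes at most
\[
C\ell^{\varpi\gamma(1-1/N)}\big(1+\rho^{\,g+\varpi(1-\gamma)}\big)|\log\ell|.
\]
For the positive part, compare the maximum with the value at $(x+z,\,y+z+h)$. For $2\ell<|z|<3\ell$ this gives
\[
E(z)+E(z+h)\ge\eps\big(2\omega(\ell)-\omega(2\ell)\big)-C\ell^{1+\gamma(1-1/N)}\ge c\,\ell^{\gamma'+\delta'}.
\]
So $E\ge c\,\ell^{\gamma+2\delta'}$ on a subset of $\{\ell<|z|<4\ell\}$ of measure at least $c\ell^n$. By \eqref{G}, this set contributes at least $c\,\ell^{g+2p\delta'}$. Altogether,
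\[
c\,\ell^{g+2p\delta'}\le C\ell^{\varpi\gamma(1-1/N)}\big(1+\ell^{(1+\delta)(g+\varpi(1-\gamma))}\big)|\log\ell|+C\ell^{g+\delta(p-sp)}.
\]
For $1/N=\delta=0$ the first two exponents on the right are $\varpi\gamma$ and $g+\varpi$. They exceed $g$ by at least $\min\{sp-\bar\gamma(p-2)_+,\varpi\}>0$. Choose $1/N$ and $\delta$ small, and then $\delta'$ small, in terms of $s$ and $p$ only. Then all three exponents on the right exceed $g+2p\delta'$. This is impossible as $\ell\to0$.

Step 3. It remains to prove $(H_1)$ when $sp\le p-2$. Here $p>2$, and by Step 2 the $v_k$ are bounded in $C^{\bar\gamma}(B_2)$. Put $\kappa=\bar\gamma(p-2)+1-sp=1-\bar\gamma>0$ and fix $N>(1+sp)/\kappa$. Choose $\rho_0<1/4$ with $|\nabla U-e|\le\eps/4$ in $B_{2\rho_0}$, and let
\[
\eta(x)=1-|x|^2/\rho_0^2,\qquad\psi=\eps\,\eta^{-N}.
\]
If the upper bound fails, then along a subsequence $v(y)-v(x)-e\cdot(y-x)-\psi(x)|y-x|$ attains a positive maximum on $B_{\rho_0}\times\overline B_{2\rho_0}$. At the maximum point $0<\ell\to0$, and
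\[
\Delta:=v(y)-v(x)-\nabla U(x)\cdot h\ge\psi(x)\ell/2.
\]
Write $\eta=\eta(x)$. For $|z|<r\le c\eta$, maximality gives $E\ge-\ell(\psi(x+z)-\psi(x))\ge-C\Delta|z|/\eta$. Hence the integral in \eqref{two} is at least $-C\Delta r^\kappa/\eta$, uniformly in $\rho$. Since $U$ is not constant, $\partial_\lambda\Psi_r\ge c_1>0$ in $B_1\times\R$, uniformly in $r$ and large $k$. Let $\rho\to0$ in \eqref{two} and use \eqref{Fk}. For $r\le(c\eta)^{1/\kappa}$ and large $k$ we get
\begin{equation}\label{damp}
\frac{c_1\eps}4\,\eta^{-N}\ell\le\frac{c_1}2\Delta\le\big|\Psi_r\big(y,v(x)+\nabla U(x)\cdot h\big)-\Psi_r\big(x,v(x)\big)\big|.
\end{equation}
The right side is at most $C\ell r^{-1-sp}$. Taking $r=(c\eta)^{1/\kappa}$, we see that $\eta$ stays bounded away from $0$.

We may therefore use \eqref{damp} with a fixed small $r$. As $k\to\infty$, $\Psi_r$ converges in $C^1_{\rm loc}$ to the function $\Psi^U_r$ defined in the same way from $U$. By (F2),
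\[
\Psi^U_r(x,U(x))=-\int_{|z|<r}G\big(U(x)-U(x+z)\big)(K-K_r)\,dz,
\]
and the gradient of this function is $O(r^{p-1-sp})$. Thus \eqref{damp} gives $\eps\le Cr^{p-1-sp}$ with $C$ independent of $r$. This is false for small $r$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S4}
\subsection{Smooth dependence on a parameter}
The following lemma is our substitute for the implicit function theorem. Its proof uses Moser's product estimates \cite{Mo}.

\begin{Lemma}\label{Lpar}
Let $(\mathcal Y,\mu)$ be a finite measure space and let $\mathcal H$ be a closed subspace of $L^2(\mu;\R^2)$. Let $F(\varsigma,\omega,z)\in\R^2$ be measurable in $\omega\in\mathcal Y$ and smooth for $|\varsigma|<\varsigma_0$, $|z|<\delta_0$, with each derivative in $(\varsigma,z)$ bounded. Suppose that $L=\partial_zF(0,\cdot,0)$ satisfies
\[
\int L\phi\cdot\phi\,d\mu\ge c_0\|\phi\|_{L^2}^2\qquad\text{for all }\phi\in\mathcal H.
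\]
Let $z_\varsigma\in\mathcal H$ be jointly measurable in $(\varsigma,\omega)$, with $z_0=0$ and $F(\varsigma,\cdot,z_\varsigma)\perp\mathcal H$ for small $\varsigma$. For each $k\ge3$ there is $\eps_k>0$ such that, if $\limsup_{\varsigma\to0}\|z_\varsigma\|_{L^\infty}<\eps_k$, then $\varsigma\mapsto z_\varsigma\in L^2(\mu)$ is of class $H^{k-2}$ near $0$. The number $\eps_k$ depends only on $k,c_0,\delta_0$ and the bounds for the $z$-derivatives of $F$ at $\varsigma=0$.
\end{Lemma}
\begin{proof}
Write $\eps=\eps_k$ and substitute $\varsigma=\delta\sin\vartheta$, so that $z$ becomes periodic in $\vartheta$. Put
\[
R(\vartheta,\omega,z)=F(\delta\sin\vartheta,\omega,z)-F(0,\omega,0)-Lz.
\]
Take $\delta$ so small that $|z|\le\eps$ and that the derivatives of $R$ of order at most $k+1$ that involve $\partial_\vartheta$ are at most $\eps$. We may also assume that $|\partial_zR|\le C\eps$ for $|z|\le3\eps$. By the Lax--Milgram lemma, $z=-\Pi R(\vartheta,\cdot,z)$, where $\Pi:L^2(\mu)\to\mathcal H$ is linear, independent of $\vartheta$, and of norm at most $1/c_0$.

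Let $\|\cdot\|$ be the norm of $L^2(d\vartheta\,d\mu)$. Let $E_N$ be the norm of the part of $z$ with frequencies above $N$ in $\vartheta$. Let $z^N$ be the de la Vall\'ee Poussin mean of $z$. It has degree less than $2N$ and satisfies $|z^N|\le3\eps$ and $\|z-z^N\|\le E_N$. The Gagliardo--Nirenberg inequality on the circle, applied for each $\omega$, gives
\[
\big\|\,|\partial_\vartheta^{k_1}z^N|\cdots|\partial_\vartheta^{k_j}z^N|\,\big\|\le C\eps^{j-1}\|\partial_\vartheta^kz^N\|\qquad\text{if }k_i\ge1,\ k_1+\dots+k_j\le k.
\]
By the chain rule, $\|\partial_\vartheta^k[R(z^N)]\|\le C\eps\|\partial_\vartheta^kz^N\|+C'$. Here $C$ depends only on the quantities in the statement, and $C'$ is independent of $N$. Since $\Pi$ preserves frequencies,
\[
c_0E_N\le\|R(z)-R(z^N)\|+N^{-k}\|\partial_\vartheta^k[R(z^N)]\|\le C\eps E_N+N^{-k}\big(C\eps\|\partial_\vartheta^kz^N\|+C'\big).
\]
Let $m_l=\max_{0\le i\le l}2^{i(k-1)}E_{2^i}$, which is finite. Splitting into dyadic frequency blocks gives $\|\partial_\vartheta^kz^{2^l}\|\le C2^lm_l+C'$. Hence $m_l\le C\eps\,m_l+C'$. For small $\eps$ the $m_l$ are bounded, so $E_N=O(N^{1-k})$ and $z\in H^{k-2}$.
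\end{proof}

\subsection{The equation of the level sets}
Put $b=a^{-1/s}$. By Proposition \ref{Pgrad} and the last condition in \eqref{DP}, there is $T_1>0$ such that
\[
\{u=t^s\}=\{P(\theta,h(\theta,t)):\theta\in M\},\qquad0<t\le T_1.
\]
Here $h$ is Lipschitz on $M\times[0,T_1]$, with $h(\cdot,0)=0$, $h<r_0/2$ and $\partial_th\ge c>0$. The quotient $\beta=h/t$ equals $(u/d^s)^{-1/s}$. Thus, uniformly as $t\to0$,
\begin{equation}\label{h}
(\nabla_\theta h,\partial_th)=(0,b(\theta))+o(1)\quad\text{a.e.},\qquad\beta=b+O(t^{\alpha_0}).
\end{equation}

Step 1. \emph{The energy.} For $\lambda_1>\lambda_2$ we have $\frac1p(\lambda_1-\lambda_2)^p=\iint_{\lambda_2<\lambda'<\lambda<\lambda_1}G'(\lambda-\lambda')\,d\lambda\,d\lambda'$. Therefore
\begin{equation}\label{cake}
\mathcal E(u)=\iint_{0<\lambda'<\lambda}G'(\lambda-\lambda')\int_{\{u>\lambda\}}\int_{\{u<\lambda'\}}K(x-y)\,dy\,dx\,d\lambda'\,d\lambda.
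\end{equation}
For $0<\tau<t<T_1$ write $X=(\theta,t)$, $Y=(\eta,\tau)$ and $\ell=|\theta-\eta|+t-\tau$. In the coordinates $P$, the part $\lambda<T_1^s$ of \eqref{cake} equals
\[
\iint_{\tau<t}A(t,\tau)\,\Phi\big(\theta,\eta,h(X),h(Y)\big)\,dX\,dY,\qquad A(t,\tau)=s^2(t\tau)^{s-1}G'(t^s-\tau^s),
\]
where
\begin{gather*}
\Phi(\theta,\eta,r_1,r_2)=\int_{r_1}^{r_0}\!\!\int_{-r_0}^{r_2}\mathbf K\,dr'\,dr+\Phi_1(\theta,r_1)+\Phi_2(\eta,r_2),\\
\mathbf K=K\big(P(\theta,r)-P(\eta,r')\big)J(\theta,r)J(\eta,r').
\end{gather*}
The smooth functions $\Phi_1,\Phi_2$ account for the points outside the collar $\{|r|<r_0\}$. Note that no derivative of $h$ appears, and that $G$ enters only through the fixed weight $A$.

Let $\cD=\partial_r+\partial_{r'}$, and use the same letter for $\partial_{r_1}+\partial_{r_2}$. Since $\cD(P(\theta,r)-P(\eta,r'))=\nu(\theta)-\nu(\eta)$, we have
\[
|\cD^i\partial_{r'}^j\mathbf K|\le C(|\theta-\eta|+|r-r'|)^{-n-sp-j}.
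\]
We evaluate $\Phi$ at
\begin{equation}\label{r12}
r_1=h(X)+z_2,\qquad r_2=h(Y)+z_2-\ell z_1,\qquad|z|<\delta_0,
\end{equation}
with $\delta_0$ small. Then $r_1-r_2\ge c(t-\tau)-C|\theta-\eta|-\delta_0\ell$. So for $r\ge r_1$ and $r'\le r_2$,
\begin{equation}\label{sep}
|\theta-\eta|+|r-r'|\asymp\ell+(r-r_1)+(r_2-r').
\end{equation}
Take $r-r_1$ and $r_2-r'$ as variables of integration and differentiate. The end points $\pm r_0$ give bounded terms. Since $n+sp>2$, we obtain
\begin{equation}\label{Phi}
|\cD^i\partial_{r_2}^j\Phi|\le C_{ij}\,\ell^{2-n-sp-j},\qquad-\partial_{r_1}\partial_{r_2}\Phi=\mathbf K\ge c\,\ell^{-n-sp}.
\end{equation}
In particular, $\ell^{n+sp-2}\Phi$ has bounded derivatives of all orders in $z$.

Define $d\mu=A\,\ell^{2-n-sp}\,dX\,dY$ on $\{0<\tau<t<T_1\}$. Fix $\kappa$ with $(sp-1)_+<\kappa<s(p-1)$. Then $\int_M\ell^{2-n-sp}d\eta\le C|t-\tau|^{-\kappa}$, and $\int_0^{T_1}|t^s-\tau^s|^{p-2}|t-\tau|^{-\kappa}\tau^{s-1}d\tau$ is bounded in $t$. Hence
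\begin{equation}\label{marg}
\text{both marginals of $\mu$ are at most }C\,t^{s-1}d\theta\,dt,
\end{equation}
and $\mu$ is finite.

Step 2. \emph{The Euler--Lagrange equation.} For $T<T_1/2$, let $\mathcal V_T$ be the space of Lipschitz functions on $M\times[0,T_1]$ that vanish for $t=0$ and for $t\ge T$. For $\phi\in\mathcal V_T$ put
\[
D\phi=\frac{\phi(X)-\phi(Y)}\ell.
\]
For small $\epsilon$, the graphs of $h+\epsilon\phi$ are the level sets of a function $u_\epsilon$, which equals $u$ where $u\ge T^s$ and vanishes outside $\Omega$. By convexity, $u$ minimizes $\mathcal E(v)-\int f(x,u(x))v\,dx$ among the functions $v$ that vanish outside $\Omega$. We compare with $u_\epsilon$, using \eqref{cake} and $\int Fv=\int_0^\infty\int_{\{v>\lambda\}}F$. By \eqref{Phi} we may differentiate in $\epsilon$ under the integral sign. This gives
\begin{equation}\label{EL}
\iint_{\tau<t}A\big(\Phi_{r_1}\phi(X)+\Phi_{r_2}\phi(Y)\big)dX\,dY+s\int\tilde f\big(P(\theta,h),t^s\big)J(\theta,h)\,\phi\,t^{s-1}dX=0,
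\end{equation}
where
\[
\tilde f(y,\lambda')=f(y,\lambda')+\int_{T_1^s}^\infty G'(\lambda-\lambda')\int_{\{u>\lambda\}}K(x-y)\,dx\,d\lambda.
\]
The added term is smooth for $\lambda'\le(T_1/2)^s$ and $y$ near $\{u\le(T_1/2)^s\}$.

Step 3. \emph{Coercivity.} We claim that for small $T$ and $\phi\in\mathcal V_T$,
\begin{equation}\label{hardy}
\int\phi^2t^{-2}\,dX\le C\int(D\phi)^2\,d\mu,
\end{equation}
with $C$ independent of $T$. For $t<T$ let $\bar\phi(X)$ be the mean of $\phi$ over the set $\{Y:|\eta-\theta|<t,\ t/4<\tau<t/2\}$. On this set $\ell\asymp t$ and $d\mu\asymp t^{-n}dX\,dY$. So $\int_{t<T}(\phi-\bar\phi)^2t^{-2}dX\le C\int(D\phi)^2d\mu$. By the inequality of Jensen and the theorem of Fubini,
\[
\int_{t<T}\bar\phi^2t^{-2}dX\le(1+o(1))\int\phi(Y)^2\int_{2\tau}^{4\tau}4t^{-3}dt\,dY=\Big(\frac38+o(1)\Big)\int\phi^2t^{-2}dX
\]
as $T\to0$. The last integral is finite, and \eqref{hardy} follows from the triangle inequality.

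The Hessian of $\Phi$ in $(r_1,r_2)$, applied to $(\phi(X),\phi(Y))$, equals
\[
\mathbf K\,\big(\phi(X)-\phi(Y)\big)^2+\phi(X)^2\,\cD^2\Phi-\big(\phi(X)^2-\phi(Y)^2\big)\,\partial_{r_2}\cD\Phi.
\]
By \eqref{Phi} and \eqref{marg}, the quadratic form of the linearization of \eqref{EL} in $h$ is therefore at least
\[
c\int(D\phi)^2d\mu-C\int\phi^2t^{s-1}dX.
\]
The last integral is at most $T^{1+s}\int\phi^2t^{-2}dX$. So by \eqref{hardy}, for small $T$ the form is at least
\begin{equation}\label{coer}
c_0\Big(\int\big((D\phi)^2+\phi(X)^2\big)d\mu+\int\phi^2t^{s-1}dX\Big),
\end{equation}
with $c_0$ independent of $T$.

\subsection{Differentiating the level sets}
Step 4. Let $V$ be a smooth vector field on $M$, or $V=t\partial_t$. Let $\chi_T(t)$ be smooth, equal to $1$ for $t\le T/2$ and to $0$ for $t\ge T$. The flow of $\chi_TV$ has the form $\Theta_\varsigma(X)=(\varphi_\varsigma(X),m_\varsigma(t))$. It preserves $\mathcal V_T$ and the order of the levels. Put
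\[
\psi_\varsigma=h\circ\Theta_\varsigma-h\in\mathcal V_T.
\]
Test \eqref{EL} with $\phi\circ\Theta_{-\varsigma}$ and change variables by $\Theta_\varsigma$ in both $X$ and $Y$. We obtain an equation of the form \eqref{EL} for $h+\psi_\varsigma$, in which $\Phi$ is replaced by
\[
\Phi^\varsigma=\frac{A(m_\varsigma(t),m_\varsigma(\tau))}{A(t,\tau)}\,j_\varsigma(X)\,j_\varsigma(Y)\,\Phi\big(\varphi_\varsigma(X),\varphi_\varsigma(Y),r_1,r_2\big).
\]
Here $j_\varsigma$ is the Jacobian of $\Theta_\varsigma$. The term containing $\tilde f$ is transformed in the same way.

We check that the new coefficients are smooth in $\varsigma$, for $|\varsigma|<\varsigma_0(T)$.
\begin{itemize}
\item The function $m_\varsigma(t)^s$ is smooth in $(\varsigma,t^s)$, with positive derivative in $t^s$. Hence the quotient of the weights $A$ has bounded $\varsigma$-derivatives.
\item Estimate \eqref{sep} remains true with $\varphi_\varsigma(X),\varphi_\varsigma(Y)$ in place of $\theta,\eta$. All derivatives $\partial_\varsigma^l\cD^i$ of $P(\varphi_\varsigma(X),r)-P(\varphi_\varsigma(Y),r')$ are $O(\ell+|r-r'|)$. Hence the first estimate in \eqref{Phi} holds for each $\partial_\varsigma^l\Phi^\varsigma$.
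\item All derivatives $\partial_y^\alpha(\lambda\partial_\lambda)^j\tilde f$ are bounded, by \eqref{f}.
\end{itemize}

We now apply Lemma \ref{Lpar}. Let $\mathcal Y$ be the disjoint union of the space of pairs $(X,Y)$, with the measure $\mu$, and of $M\times(0,T_1/2)$, with the measure $t^{s-1}dX$. To $\phi\in\mathcal V_T$ associate $z[\phi]=(D\phi,\phi(X))$ on the first part and $z[\phi]=(0,\phi)$ on the second. Let $\mathcal H$ be the closure of $z[\mathcal V_T]$. On the first part let $F$ be the $z$-gradient of $\ell^{n+sp-2}\Phi^\varsigma$, with $r_1,r_2$ given by \eqref{r12}. On the second part let $F$ be given by the transformed $\tilde f$ term, evaluated at $h+z_2$. The transformed equation says that
\[
F(\varsigma,\cdot,z[\psi_\varsigma])\perp\mathcal H,
\]
and \eqref{coer} is the coercivity hypothesis. The number $\eps_k$ does not depend on $T$. On the other hand, by \eqref{h} and the continuity of $b$,
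\[
\limsup_{\varsigma\to0}\|z[\psi_\varsigma]\|_{L^\infty}\le C\limsup_{\varsigma\to0}\|\nabla\psi_\varsigma\|_{L^\infty}=o(1)\qquad\text{as }T\to0.
\]
So the lemma applies for $T\le T_k$. By \eqref{hardy}, the map $\varsigma\mapsto\psi_\varsigma/t\in L^2(dX)$ is then of class $C^{k-3}$ near $0$. Its derivatives at $\varsigma=0$ are the distributions $t^{-1}(\chi_TV)^jh$. Therefore
\begin{equation}\label{L2}
t^{-1}V^jh\in L^2\big(M\times(0,T/2)\big),\qquad j\le k-3.
\end{equation}

Step 5. Choose finitely many vector fields $V_i$ that span the tangent spaces of $M$. The operator $\sum V_i^{2j}+(t\partial_t)^{2j}$ is elliptic in the variables $(\theta,\log t)$. In these variables, \eqref{L2} and interior elliptic estimates give
\begin{equation}\label{Hj}
\|\beta\|_{H^{2j}(M\times(t/4,2t))}\le C_j\,t^{-1/2}\qquad\text{for small }t,\quad2j\le k-3.
\end{equation}
With $k$ fixed and large, this shows that $h$ is $C^1$ for $0<t\le T_*$, for some $T_*>0$. By \eqref{h} it is $C^1$ up to $t=0$. Now fix $T\le T_*$ for which \eqref{coer} holds. Then $\|\nabla\psi_\varsigma\|_{L^\infty}\to0$ as $\varsigma\to0$, so Step 4 applies for every $k$ with this $T$. Thus $h$ is smooth for $0<t<T/2$, and \eqref{Hj} holds for all $j$.

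The point is that the loss $t^{-1/2}$ in \eqref{Hj} does not depend on $j$. The difference $\beta(\theta,t)-\beta(\theta,t/2)$ is $O(t^{\alpha_0})$ in $L^\infty$ by \eqref{h}, and $O(t^{-1/2})$ in every $H^{2j}$. By interpolation, all its derivatives in $(\theta,\log t)$ are $O(t^\alpha)$ for each $\alpha<\alpha_0$. Summing over the dyadic scales below $t$, we conclude that
\begin{equation}\label{con}
b\in C^\infty(M),\qquad\beta-b\in\cS^{\alpha_0}.
\end{equation}
Finally, $\log d=\log t+\log\beta(\theta,t)$. By the implicit function theorem, $t/d-1/b$ belongs to $\cS^{\alpha_0}$ as a function of $(\theta,d)$. Since $u/d^s=(t/d)^s$ and $a=b^{-s}$, Theorem \ref{T1} follows. \qed

\section{Proof of Theorem \ref{T2}}\label{S5}
Let $\eps=\min\{\alpha_0,s\}$. For $m\ge\eps$ put $\cQ^m_+=\cQ^m\cap\cS^\eps$. Taylor's formula shows that, for smooth $F$ and $\psi\in\cQ_+^m$,
\begin{equation}\label{alg}
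\cQ_+^m\cdot\cQ_+^m\subset\cQ_+^{m+\eps},\qquad F(b+\psi)-F(b)-F'(b)\psi\in\cQ_+^{m+\eps}.
\end{equation}
The exponents of the results are sums of the given exponents.

Fix a cutoff $\chi(t)$ that equals $1$ near $0$ and is supported in a small interval on which $|\beta-b|\le b/10$. Put $w=\chi\,(\beta-b)$. By \eqref{con}, $w\in\cQ_+^\eps$. We assume that $w\in\cQ_+^m$ with exponents in $\mathcal I$, and prove the same with $m+\eps$ in place of $m$. The sign $\equiv$ will mean equality modulo functions in $\cQ^{m+\eps}$ with exponents in $\mathcal I\cup\{0\}$.

Step 1. \emph{The potential of a level set.} For $x=P(\theta,h(\theta,\tau)+\varrho)$ define
\[
\cK(\theta,\tau,\varrho)=\int_{\{u<\tau^s\}}K(x-y)\,dy\ \ (\varrho>0),\qquad\cK(\theta,\tau,\varrho)=-\int_{\{u>\tau^s\}}K(x-y)\,dy\ \ (\varrho<0).
\]
Write $K(z)=\int_0^\infty R^{-n-sp}\kappa(z/R)\,dR/R$ with a radial $\kappa\in C_c^\infty(\R^n)$, and split this integral with a smooth cutoff at a small value of $R$. The large values of $R$ give a smooth kernel, and hence a smooth function of $(\theta,\varrho)$. For small $R$ substitute
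\[
y=P\big(\eta,h(\eta,\tau)\mp Rz_n\big),\qquad\eta=\exp_\theta(Rz'),\quad z_n>0,
\]
according as $\pm\varrho>0$. This part of $\cK$ becomes
\[
\int_0^\infty R^{-sp}\,\mathcal G^\pm\big(\theta,\tau;R,|\varrho|/R\big)\frac{dR}R,
\]
where $\mathcal G^\pm$ is smooth and compactly supported in $(R,|\varrho|/R)\in[0,\infty)^2$.

Both parts depend on $\tau$ only through the function $h(\cdot,\tau)\in C^\infty(M)$, and they depend smoothly on it. Moreover $h=\tau\beta\in\cQ^{m+1}\cap\cS^1$. Lemma \ref{Lmellin} therefore gives, as $\pm\varrho\downarrow0$,
\begin{equation}\label{pot}
\cK\sim\sum_{j\ge0}c_j^\pm(\theta,\tau)|\varrho|^{j-sp}+\sum_{j\ge0}\big(e_j^\pm(\theta,\tau)+\tilde e_j^\pm(\theta,\tau)\log|\varrho|\big)\varrho^j.
\end{equation}
The logarithms are absent unless $sp\in\N$. Each coefficient is a smooth function of $\theta$ plus an element of $\cQ^{m+1}\cap\cS^1$ in $\tau$. For any $N$, truncating at a high order leaves a remainder that is $O(|\varrho|^N)$ together with all its derivatives $\nabla_\theta$, $\tau\partial_\tau$, $\varrho\partial_\varrho$. The leading term is that of the tangent half-space. Hence $c_0^\pm=\pm c_0$ with the same $c_0$ on both sides, and $c_0(\theta,0)=c_*$ is a positive constant.

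Step 2. \emph{The pointwise equation.} The double integral in \eqref{EL} converges absolutely, so it is the limit of the integrals over $\log(t/\tau)>\delta$. In the truncated integrals we may treat the terms with $\phi(X)$ and $\phi(Y)$ separately. Integrating $\Phi_{r_1}$ in $\eta$, or $\Phi_{r_2}$ in $\theta$, gives $-J\cK$. For small $t$ we obtain
\[
\PV\int_0^{T_1}s\tau^{s-1}G'(t^s-\tau^s)\,\cK\big(\theta,\tau,h(\theta,t)-h(\theta,\tau)\big)\,d\tau=\tilde f\big(P(\theta,h(\theta,t)),t^s\big).
\]
The principal value converges locally uniformly, because $c_0^\pm=\pm c_0$ and $p-2-sp>-2$. The part of the integral with the factor $1-\chi(\tau)$ is a smooth function of $(\theta,h(\theta,t),t^s)$, and we move it to the right. Multiply by $t^s$ and set $\tau=\lambda t$. Since $h\in\cQ^{m+1}$, hypothesis \eqref{f} gives
\begin{equation}\label{E}
\PV\int_0^\infty k(\lambda)\,\chi(\lambda t)\,t^{sp}\cK\big(\theta,\lambda t,h(\theta,t)-h(\theta,\lambda t)\big)\,d\lambda\equiv0,
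\end{equation}
where $k(\lambda)=s(p-1)|1-\lambda^s|^{p-2}\lambda^{s-1}$. We claim that the left side is $\equiv c_*sp\,b^{-1-sp}\,\mathcal Tw$, where
\[
\mathcal Tw(t)=\PV\int_0^\infty\frac{k(\lambda)}{|1-\lambda|^{1+sp}}\big(\lambda w(\lambda t)-w(t)\big)\,d\lambda.
\]
Here and below we omit $\theta$. To prove the claim, insert a smooth partition of unity $\chi_0(\lambda)+\chi_\infty(\lambda)=1$, with $\chi_0=0$ for $\lambda\ge3$ and $\chi_\infty=0$ for $\lambda\le2$.

Step 3. \emph{The part with $\chi_0$.} For small $t$ we have $\chi(\lambda t)=1$ and
\[
\varrho=t(1-\lambda)(b+\psi),\qquad\psi=\frac{w(t)-\lambda w(\lambda t)}{1-\lambda}.
\]
The function $\psi$ belongs to $\cQ_+^m$, with values in the space of functions of $(\theta,\lambda)$ whose derivatives $\nabla_\theta$, $\lambda\partial_\lambda$ are all bounded. The integral of $\chi_0k\sgn(1-\lambda)|1-\lambda|^{-sp}$ against such a function is a continuous functional, in the principal value sense.

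Insert \eqref{pot}. Every term but the first is absolutely integrable against $k$, and carries a factor $t^j$ with $j\ge1$ or a factor $t^{sp+j}$, up to logarithms. So it is $\equiv0$, and so is the remainder. The first term is
\[
\sgn(1-\lambda)\,|1-\lambda|^{-sp}\,c_0(\theta,\lambda t)\,(b+\psi)^{-sp}.
\]
By \eqref{alg}, $c_0(\theta,\lambda t)(b+\psi)^{-sp}\equiv-c_*sp\,b^{-1-sp}\psi$. This gives the $\chi_0$ part of the claim.

Step 4. \emph{The part with $\chi_\infty$.} Put $\xi=t/\tau\le1/2$. Then
\[
k(\lambda)t^{sp}\,d\lambda=s(p-1)\,\xi^s(1-\xi^s)^{p-2}\,\tau^{sp}\,\frac{d\tau}\tau,\qquad\varrho=-\tau\big(\beta(\tau)-\xi B\big),
\]
where $B=\beta(t)$. For the moment regard $B$ as a free parameter with $|B-b|\le b/5$. By \eqref{pot} and \eqref{alg},
\[
\chi(\tau)\tau^{sp}\cK=-c_*\chi(\tau)(b-\xi B)^{-sp}+c_*sp\,(b-\xi B)^{-1-sp}w(\tau)+\Xi,
\]
where $\Xi\in\cQ_+^{m+\eps}$ as a function of $\tau$ with values in the smooth functions of $(\theta,\xi,B)$. Apply Lemma \ref{Lmellin} to each of the three terms. Because of the factor $\xi^s$, the new exponents $is+j$ are at least $s$. So the integral equals $I_0(B)+I_1(t,B)+I_2(t,B)$, where
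\begin{align*}
I_0(B)&=-c_*\int\chi_\infty k\,(\lambda b-B)^{-sp}\,d\lambda,\\
I_1(t,B)&=c_*sp\int\chi_\infty k\,(\lambda b-B)^{-1-sp}\lambda w(\lambda t)\,d\lambda\in\cQ_+^m,
\end{align*}
and $I_2\in\cQ_+^{m+\eps}$. All three are smooth in $B$. Now set $B=b+w(t)$. By \eqref{alg},
\[
I_0(B)\equiv I_0'(b)\,w(t),\qquad I_1(t,B)\equiv I_1(t,b),\qquad I_2(t,B)\equiv0.
\]
This gives the $\chi_\infty$ part of the claim. By \eqref{E} we conclude that $\mathcal Tw\equiv0$.

Step 5. \emph{Inverting $\mathcal T$.} The substitution $\lambda\mapsto1/\lambda$ on $(1,\infty)$ shows that $\mathcal Tt^\zeta=s(p-1)\Lambda(\zeta)t^\zeta$. Hence
\[
\widehat{\mathcal Tw}(\zeta)=s(p-1)\Lambda(\zeta)\,\widehat w(\zeta)\qquad\text{for }-1<\re\zeta<\eps.
\]
As $t\to\infty$, $\mathcal Tw$ and all its derivatives $\nabla_\theta$, $t\partial_t$ are $O(t^{-1-s})$. Since $\mathcal Tw\equiv0$, the left side continues meromorphically to $\re\zeta<m+\eps$, with poles in $\mathcal I\cup\{0\}$ and with rapid decay. By Lemma \ref{Lzero} we may divide by $\Lambda$. So $\widehat w$ continues to the same half-plane, with finitely many poles and with rapid decay. It is holomorphic for $\re\zeta<\eps$, so all its poles lie in $\mathcal I$. Thus $w\in\cQ_+^{m+\eps}$ with exponents in $\mathcal I$, and the induction is complete.

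Step 6. As a function of $(\theta,d)$, the quotient $q=t/d$ satisfies $q=1/\beta(\theta,qd)$ and $q-1/b\in\cQ_+^\eps$. If $q-1/b\in\cQ_+^m$, then substituting into the expansion of $\beta$ and using \eqref{alg} gives $q-1/b\in\cQ_+^{m+\eps}$. The exponents stay in $\mathcal I$, which is closed under addition. Hence $u/d^s=q^s$ has the stated expansion. \qed

\section{Proof of Theorem \ref{T3}}\label{S6}
Put $\mathcal N=\N_0+s\N_0$. Suppose that $u/d^s$ is smooth up to the boundary. Then so is $t=d\,(u/d^s)^{1/s}$, and $\beta$ is smooth up to $t=0$. The coefficients in \eqref{pot} are then smooth in $\tau$, and there are no logarithms because $sp\notin\N$. Let $H^\pm(\theta)=e_0^\pm(\theta,0)$. We compute the coefficient of $t^{sp}$ in equation \eqref{E}.

Since $f=1$, all exponents of the right side of that equation lie in $\mathcal N$. Subtract the terms $H^\pm$ from $\cK$. By Steps 3 and 4 of Section \ref{S5}, the rest of $\cK$ produces only exponents in $\mathcal N$ and exponents that are at least $sp+1$. The subtracted terms contribute
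\[
t^sH^+\int_0^tG'(t^s-\tau^s)\,d(\tau^s)+t^sH^-\int_t^\infty\chi(\tau)\,G'(\tau^s-t^s)\,d(\tau^s).
\]
The first summand equals $H^+t^{sp}$. After an integration by parts, the second is $t^s$ times a smooth function of $t^s$. Since $sp\notin\mathcal N$, it follows that $H^+=0$ on $M$.

By definition, $H^+(\theta)$ is the constant term in the expansion of
\[
\int_{\R^n\setminus\Omega}K\big(P(\theta,\varrho)-y\big)\,dy\qquad\text{as }\varrho\downarrow0.
\]
Suppose first that $sp<1$. Choose $\theta\in M$ on the boundary of a half-space $\Pi\supset\Omega$. The integral equals $c_*\varrho^{-sp}+\int_{\Pi\setminus\Omega}K(P(\theta,\varrho)-y)\,dy$, and the second term stays above a positive constant. All other terms of the expansion tend to $0$. So $H^+(\theta)>0$, a contradiction.

Suppose next that $\Omega$ is a ball; by scaling we may take the unit ball. Expanding the spherical means of $K$ in powers of $|x|^2$ gives
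\[
\int_{|y|>1}K(x-y)\,dy=\frac{|S^{n-1}|}{sp}\,{}_2F_1\Big(\frac{n+sp}2,\frac{sp}2;\frac n2;|x|^2\Big).
\]
By Gauss's connection formula at $|x|=1$,
\[
H^+=\frac{|S^{n-1}|}{sp}\,\frac{\Gamma(n/2)\,\Gamma(-sp)}{\Gamma(-sp/2)\,\Gamma((n-sp)/2)}.
\]
This is not zero, because $sp\notin\N$. The contradiction proves Theorem \ref{T3}. \qed

\end{document}
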